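\documentclass[10pt]{article}
\usepackage[top=1in,bottom=1in,left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{On tensors of rank $r$ and their restrictions of size $2r-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A matrix of rank $r$ has an $r\times r$ submatrix of rank $r$. We prove a
sharp analog for tensors of every order: over a field with at least $r$
elements, a tensor of rank $r$ restricts to an $a_1\times\cdots\times a_d$
tensor of rank $r$ with $\sum_j(a_j-1)\le 2r-2$. Hence real and complex
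tensors of rank at most $k$ are characterized by polynomial conditions of
degree $(2k)^{O(k^2)}$, in all formats and orders. We also extend Kruskal's
theorem to arbitrary sums of rank one tensors.
\end{abstract}

\section{Introduction}

Let $V_1,\ldots,V_d$ be vector spaces of dimensions $n_1,\ldots,n_d\ge1$ over
a field $\F$, and let $\cT\in V_1\otimes\cdots\otimes V_d$. A
\emph{decomposition} of $\cT$ is a finite unordered family of nonzero tensors
$v_1\otimes\cdots\otimes v_d$ with sum $\cT$. The least length of a
decomposition is $\rank\cT$, and a decomposition of that length is
\emph{minimal}. A \emph{restriction} of $\cT$ is a tensor
$(\pi_1\otimes\cdots\otimes\pi_d)\cT$, where the $\pi_j:V_j\to\F^{a_j}$ are
linear and $a_j\ge1$. Its rank is at most $\rank\cT$. If $a_j=1$, the $j$-th
factor is contracted away and the order drops. The \emph{size} of a tensor of
format $a_1\times\cdots\times a_d$ is
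\[
(a_1-1)+\cdots+(a_d-1),
\]
the dimension of the corresponding Segre variety. Up to order and up to factors
of dimension one, there are only finitely many formats of a given size.

For matrices, the condition $\rank\le k$ can be tested on the
$(k+1)\times(k+1)$ submatrices, which have size $2k$. One would like to
characterize tensors of small rank or border rank in the same way, and the
first question is how large the test formats must be. Friedland \cite{Fri13}
characterized the tensors in $\C^{4\times4\times4}$ of border rank at most $4$;
see also \cite{FG12}. His equations involve either three $4\times 4$ slices or
a $3\times3\times4$ restriction, so they live in size at most $8=2\cdot 4$.
For general $k$ one can reduce every factor to dimension $k+1$. See
\cite{LM04,AR08} for border rank, and \cite{Kar22} for rank and other notions
of rank. This gives size $dk$, which grows with the order. Draisma and Kuttler
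\cite{DK14} proved by a noetherianity argument that for border rank the test
formats can be bounded in terms of $k$ alone. Their argument gives no explicit
bound, and it concerns closed sets. The set of tensors of rank at most $k$ is
in general not closed.

This paper treats the question for rank. Our first main result, Theorem
\ref{minor}, is that \emph{every tensor of rank $r\ge1$ has a restriction of
rank $r$ and size at most $2r-2$}, provided that $|\F|\ge r$. Thus the bound
for matrices holds unchanged in every order. For $d=3$ it gives an
$a\times b\times c$ restriction with $a+b+c\le 2r+1$, in place of the format
$r\times r\times r$. Uniqueness of the minimal decomposition has a witness of
size $3r-3$ (Theorem \ref{unique}). Both bounds are attained for every $r$. We
deduce that $\rank\cT\le k$ if and only if the same holds for an explicit
finite list of restrictions of size at most $3k$ (Theorem \ref{test}). Over
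$\R$ and $\C$ this gives a description of degree $(2k)^{O(k^2)}$ in all formats.

Our second main result, Theorem \ref{blocks}, applies to \emph{any} finite
family of rank one tensors. The dimensions spanned by the factors of its
subfamilies determine a partition of the family into \emph{blocks}. Rank is
additive over the blocks, every minimal decomposition of the sum splits along
them, and a block with $t$ terms lies in a format of size at most $2t-2$. If all
blocks are single terms, this is the uniqueness theorem of Lovitz and Petrov
\cite{LP23}, which contains that of Kruskal \cite{Kru77}.

The proofs go as follows. Subtract two decompositions of a tensor, and split the
resulting relation into connected pieces. Lovitz and Petrov showed that a
connected family spans a format of small size. We need a relative form of their
inequality: deleting $t$ terms from a connected family lowers the size by at
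most $t$. By the matroid union theorem, we can then project onto the format
spanned by any subfamily and kill a different term for each dimension lost.
This is the substitution method (see e.g.\ \cite{AFT11}), applied to all
factors at once. It shows that the terms of one decomposition in a connected
piece form what we call a dense family. Overlapping dense families have a dense
union, and the maximal ones are the blocks. A factor which is spanned by no
block can be reduced by one dimension without changing the rank. Grouping terms
into clusters that depend on few variables is an idea familiar from the
reconstruction of depth three circuits \cite{KS09,BSV21,PSV24}.

Two questions are not settled here. We do not prove a linear bound for border
rank, so we obtain no new equations for secant varieties. Also, the best size
in Theorem \ref{test} is only shown to lie between $2k$ and $3k$.

In \S2 we fix notation and prove the relative inequality. In \S3 we introduce
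blocks and prove the additivity theorem. In \S4 we construct the small
restrictions and show that the bounds are sharp. In \S5 we characterize tensors
of rank at most $k$.

\section{Preliminary results}

All families are finite and indexed, so repetitions are allowed. Let
$S=(x_i)$ be a family of rank one tensors
$x_i=x_{i,1}\otimes\cdots\otimes x_{i,d}$. For a subfamily $A$ put
\[
\Sigma A=\sum_{i\in A}x_i,\qquad V_j(A)=\spn(x_{i,j}:i\in A),
\]
and, if $A$ is nonempty,
\[
s(A)=\sum_{j=1}^d\bigl(\dim V_j(A)-1\bigr).
\]
The function $s$ is monotone and vanishes on single terms. Since the dimension
of a span is submodular,
\begin{equation}\label{submod}
s(A\cup B)+s(A\cap B)\le s(A)+s(B)\qquad\text{if }A\cap B\ne\emptyset .
\end{equation}

We use three standard facts. A subfamily of a minimal decomposition is a
minimal decomposition of its sum. If $\cT\in U_1\otimes\cdots\otimes U_d$ with
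$U_j\subseteq V_j$, then every minimal decomposition $Q$ of $\cT$ has
$V_j(Q)\subseteq U_j$, since otherwise a projection of $V_j$ onto $U_j$ would
kill a term. Consequently, linear maps $\pi_j$ that are injective on the $U_j$
preserve the rank of $\cT$ and induce a bijection on minimal decompositions.

A nonempty family $S$ of nonzero vectors is \emph{connected} if
$\spn A\cap\spn(S\setminus A)\ne0$ for every nonempty proper subfamily $A$. By
repeated splitting, every family of nonzero vectors is partitioned into
connected subfamilies whose spans form a direct sum. We call them its
\emph{components}. If the family sums to zero, then so does each component.

When $A$ is a single term, the next lemma is the splitting theorem of Lovitz
and Petrov \cite{LP23}. The proof adapts their argument, which adds one circuit
at a time and then uses induction on the number of factors.

\begin{lemma}\label{relative}
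Let $S$ be a connected family of rank one tensors, and let
$\emptyset\ne A\subseteq S$. Then
\[
s(S)-s(A)\le\dim\spn S-\dim\spn A\le|S\setminus A| .
\]
\end{lemma}

\begin{proof}
The second inequality is clear, and for $d=1$ the first is an equality.

Let $d=2$, and write $x_i=u_i\otimes w_i$. It suffices to find, whenever
$A\ne S$, a nonempty $I\subseteq S\setminus A$ with
\begin{equation}\label{ear}
s(A\cup I)-s(A)\le|I|-1\le\dim\spn(A\cup I)-\dim\spn A .
\end{equation}
Indeed, we can then replace $A$ by $A\cup I$, repeat, and add the inequalities.

As $S$ is connected, there is an inclusion-minimal $I\subseteq S\setminus A$
with $\spn I\cap\spn A\ne0$. By minimality $I$ is linearly independent, and any
$|I|-1$ of its members are independent modulo $\spn A$. This is the right half
of \eqref{ear}. Choose
\[
0\ne z=\sum_{i\in I}c_i\,u_i\otimes w_i\in\spn A\subseteq V_1(A)\otimes V_2(A).
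\]
All $c_i$ are nonzero, again by minimality. Put
$m_j=\dim V_j(A\cup I)-\dim V_j(A)$, and let $\bar u_i$ be the class of $u_i$
modulo $V_1(A)$. The $\bar u_i$, $i\in I$, span a space of dimension $m_1$, and
$\sum_{i\in I}c_i\,\bar u_i\otimes w_i=0$. Sylvester's rank inequality gives
$m_1+\dim V_2(I)\le|I|$. Since $z$ is a nonzero element of
$V_1\otimes(V_2(A)\cap V_2(I))$, we have $m_2\le\dim V_2(I)-1$. Hence
$m_1+m_2\le|I|-1$, which is the left half of \eqref{ear}.

For $d>2$ write $x_i=u_i\otimes x_{i,d}$ with
$u_i\in V_1\otimes\cdots\otimes V_{d-1}$. The family $(u_i)$ is connected,
because a splitting of it would split $S$. Apply the case of two factors to
$u_i\otimes x_{i,d}$, and the induction hypothesis to $(u_i)$.
\end{proof}

We also need the matroid union theorem of Edmonds and Nash-Williams
\cite[Chapter 42]{Sch03}.

\begin{theo}\label{union}
Let $M_1,\ldots,M_d$ be matroids on a finite set $S$, with rank functions
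$\rho_1,\ldots,\rho_d$. The largest cardinality of $I_1\cup\cdots\cup I_d$,
where $I_j$ is independent in $M_j$, equals
\[
\min_{X\subseteq S}\Bigl(|S\setminus X|+\sum_{j=1}^d\rho_j(X)\Bigr).
\]
\end{theo}

\section{Blocks of a sum of rank one tensors}

\begin{lemma}\label{key}
Let $S$ be a connected family of rank one tensors with $\Sigma S=0$, and let
$\emptyset\ne A\subseteq S$. Then
\[
\rank\Sigma A+s(S)-s(A)\le|S\setminus A| .
\]
\end{lemma}

\begin{proof}
Put $m=s(S)-s(A)$. Let $M_j$ be the matroid on $S$ represented by the classes
of the vectors $x_{i,j}$ in $V_j/V_j(A)$. For $X\subseteq S$, Lemma
\ref{relative} applied to $X\cup A$ gives
\[
\sum_j\rho_j(X)=s(X\cup A)-s(A)\ge m-|S\setminus X| .
\]
By Theorem \ref{union} there are sets $I_j$, independent in $M_j$, whose union
$I$ has at least $m$ elements. The members of $A$ are loops in every $M_j$, so
$I\cap A=\emptyset$.

The vectors $x_{i,j}$, $i\in I_j$, are independent modulo $V_j(A)$. Hence there
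is a linear map $\pi_j:V_j\to V_j$ that kills them and is the identity on
$V_j(A)$. The map $\pi=\pi_1\otimes\cdots\otimes\pi_d$ fixes the terms of $A$
and kills those of $I$. Applying it to $\Sigma S=0$, we obtain
\[
\Sigma A=-\sum_{i\in S\setminus(A\cup I)}\pi(x_i).
\]
The right side has at most $|S\setminus A|-m$ terms, each of rank at most one.
\end{proof}

We apply the lemma to $S=D\sqcup(-P)$, where $D$ and $P$ are two families with
the same sum. If this $S$ is connected, then since $s(D)\le s(S)$,
\begin{equation}\label{exchange}
s(D)-s(A)\le|D\setminus A|+|P|-\rank\Sigma A
\qquad\text{for }\emptyset\ne A\subseteq D .
\end{equation}

Let $c>0$. A nonempty family $D$ of rank one tensors is \emph{$c$-dense} if
\[
s(D)-s(A)\le c\,|D\setminus A|\qquad\text{for all }\emptyset\ne A\subseteq D .
\]
The inclusion-maximal $c$-dense subfamilies of a family $Q$ are its
\emph{$c$-blocks}. A \emph{block} is a $2$-block.

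\begin{lemma}\label{partition}
The $c$-blocks partition $Q$. Every $c$-block $B$ satisfies
$s(B)\le c(|B|-1)$.
\end{lemma}

\begin{proof}
Put $\delta(A)=s(A)-c|A|$. Then $D$ is $c$-dense exactly when
$\delta(D)\le\delta(A)$ for all nonempty $A\subseteq D$. If $D$ is $c$-dense
and $A$ meets $D$, then \eqref{submod} gives
\begin{equation}\label{absorb}
\delta(A\cup D)\le\delta(A)+\delta(D)-\delta(A\cap D)\le\delta(A).
\end{equation}
Let $D,D'$ be intersecting $c$-dense subfamilies, and let
$\emptyset\ne A\subseteq D\cup D'$. We may assume that $A$ meets $D$. Then
$A\cup D$ meets $D'$, and two applications of \eqref{absorb} give
$\delta(D\cup D')\le\delta(A\cup D)\le\delta(A)$. So $D\cup D'$ is $c$-dense,
and distinct $c$-blocks are disjoint. They cover $Q$ because single terms are
$c$-dense. The bound on $s(B)$ is the definition with $|A|=1$.
\end{proof}

\begin{theo}\label{blocks}
Let $Q$ be any family of rank one tensors over any field, with blocks
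$B_1,\ldots,B_b$. Put $\cT=\Sigma Q$ and $\cT_i=\Sigma B_i$. Then
\[
\rank\cT=\rank\cT_1+\cdots+\rank\cT_b,
\]
and the minimal decompositions of $\cT$ are exactly the unions of minimal
decompositions of $\cT_1,\ldots,\cT_b$. The tensor $\cT_i$ lies in
$V_1(B_i)\otimes\cdots\otimes V_d(B_i)$, a format of size at most $2|B_i|-2$.
\end{theo}

\begin{proof}
Let $P$ be a minimal decomposition of $\cT$. Let $D\sqcup(-P')$ be a component
of $Q\sqcup(-P)$, with $D\subseteq Q$ and $P'\subseteq P$. Then $P'$ is a
minimal decomposition of $\Sigma D$. In particular $D\ne\emptyset$, since
otherwise $P'$ would be empty too. For $\emptyset\ne A\subseteq D$ we have
\[
|P'|=\rank\Sigma D\le\rank\Sigma A+|D\setminus A| .
\]
Now \eqref{exchange} gives $s(D)-s(A)\le2|D\setminus A|$. So $D$ is $2$-dense
and lies in one block.

Collecting the components block by block, we partition $P$ into decompositions
of $\cT_1,\ldots,\cT_b$. They are minimal, so the ranks add. It follows that
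any union of minimal decompositions of the $\cT_i$ is minimal. The last
assertion is Lemma \ref{partition}.
\end{proof}

If $s(A)\ge2|A|-1$ for all $A\subseteq Q$ with $|A|\ge2$, then all blocks are
single terms, and $Q$ is the unique minimal decomposition of its sum. This is
the criterion of \cite{LP23}.

Rank is not additive under direct sums in general \cite{Shi19}. Theorem
\ref{blocks} gives additivity under a condition of Kruskal type on just one of
the summands.

\begin{corol}
Suppose that $\cT''$ has a decomposition $Q''$ such that
$\sum_j\dim V_j(A)>2|A|$ for all nonempty $A\subseteq Q''$. Then for every
tensor $\cT'$ of the same order,
\[
\rank(\cT'\oplus\cT'')=\rank\cT'+\rank\cT'',
\]
and every minimal decomposition of $\cT'\oplus\cT''$ is a union of minimal
decompositions of the summands. In particular, this holds if $\cT''$ is a sum
of fewer than $3n/2$ general rank one tensors in $\C^{n\times n\times n}$.
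\end{corol}

\begin{proof}
Let $Q'$ be a decomposition of $\cT'$. For nonempty $A'\subseteq Q'$ and
$A''\subseteq Q''$,
\[
s(A'\cup A'')-s(A')=\sum_j\dim V_j(A'')>2|A''| .
\]
So no $2$-dense family meets both $Q'$ and $Q''$, and the blocks of
$Q'\sqcup Q''$ are those of $Q'$ together with those of $Q''$. Apply Theorem
\ref{blocks} to the three families. In the example,
$\sum_j\dim V_j(A)=3\min(|A|,n)>2|A|$.
\end{proof}

\section{Restrictions of size $2r-2$ of tensors of rank $r$}

Fix $j$ and a nonzero $u\in V_j$, where $n_j\ge2$. A bar denotes the image of a
tensor or a family under the quotient map $V_j\to V_j/\F u$. Let
$\emptyset\ne A\subseteq D$, and assume that no term of $D$ is killed. Then
$s(\bar D)\ge s(D)-1$ and $s(\bar A)\le s(A)$, so
\begin{equation}\label{quot}
s(D)-s(A)\le s(\bar D)-s(\bar A)+1 .
\end{equation}

\begin{lemma}\label{step}
Let $Q$ be a minimal decomposition of $\cT\ne0$.
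\begin{enumerate}
\item If $u\notin V_j(B)$ for every block $B$ of $Q$, then $\bar Q$ is a
minimal decomposition of $\bar\cT$.
\item If $Q$ is the only minimal decomposition of $\cT$, and $u\notin V_j(B)$
for every $3$-block $B$ of $Q$, then $\bar Q$ is the only minimal decomposition
of $\bar\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases no term of $Q$ is killed.

1. Suppose not. Choose an inclusion-minimal $D\subseteq Q$ with
$\rank\Sigma\bar D<|D|$, and a decomposition $P$ of $\Sigma\bar D$ with
$|P|<|D|$. Some component of $\bar D\sqcup(-P)$ has more terms from $\bar D$
than from $-P$. By the choice of $D$, this component contains all of $\bar D$.
Discarding the other components, we may assume that $\bar D\sqcup(-P)$ is
connected.

For a nonempty proper subfamily $A$ of $D$ we have $\rank\Sigma\bar A=|A|$.
Hence \eqref{exchange} gives
\[
s(\bar D)-s(\bar A)\le|D\setminus A|+(|D|-1)-|A|=2|D\setminus A|-1 .
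\]
By \eqref{quot}, $D$ is $2$-dense. So it lies in a block, and
$u\notin V_j(D)$. The quotient map is therefore injective on $V_j(D)$, and
$\rank\Sigma\bar D=\rank\Sigma D=|D|$. This is a contradiction.

2. Call a family $D$ \emph{rigid} if it is the only decomposition of $\Sigma D$
with at most $|D|$ terms. All subfamilies of $Q$ are rigid. Suppose that
$\bar Q$ is not. Choose an inclusion-minimal $D\subseteq Q$ such that $\bar D$
is not rigid, and a decomposition $P\ne\bar D$ of $\Sigma\bar D$ with
$|P|\le|D|$. Let $\bar D_i\sqcup(-P_i)$ be the components of
$\bar D\sqcup(-P)$.

If every $D_i$ were a proper subfamily of $D$, then for each $i$ either
$P_i=\bar D_i$ or $|P_i|>|D_i|$. As $|P|\le|D|$, this would force $P=\bar D$.
So one component contains all of $\bar D$. Apply \eqref{exchange} to that
component, and then \eqref{quot}. For every nonempty proper subfamily $A$ of
$D$ we have $\rank\Sigma\bar A=|A|$, and we get
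\[
s(D)-s(A)\le2|D\setminus A|+1\le3|D\setminus A| .
\]
Thus $D$ lies in a $3$-block, and the quotient map is injective on $V_j(D)$.
Since $D$ is rigid, so is $\bar D$. This is a contradiction.
\end{proof}

\begin{lemma}\label{free}
Let $Q$ be a family of $r\ge1$ rank one tensors in a format of size greater
than $c(r-1)$. Then there is $j$ such that $V_j(B)\ne V_j$ for every $c$-block
$B$ of $Q$. In particular $n_j\ge2$.
\end{lemma}

\begin{proof}
Otherwise $\sum_j(n_j-1)\le\sum_Bs(B)\le c(r-1)$, by Lemma \ref{partition}.
\end{proof}

\begin{theo}\label{minor}
Let $\cT\in V_1\otimes\cdots\otimes V_d$ have rank $r\ge1$, and let
$|\F|\ge r$. Then there are surjective linear maps $\pi_j:V_j\to\F^{a_j}$ with
\[
\sum_{j=1}^d(a_j-1)\le2r-2,\qquad
\rank\,(\pi_1\otimes\cdots\otimes\pi_d)\cT=r .
\]
If $\F$ is infinite, then the $a_j$ can be chosen so that this holds for all
$(\pi_1,\ldots,\pi_d)$ in a nonempty Zariski open set.
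\end{theo}

\begin{proof}
Let $Q$ be a minimal decomposition. If the size of $\cT$ exceeds $2r-2$, choose
$j$ by Lemma \ref{free} with $c=2$. There are at most $r$ blocks, and since
$|\F|\ge r$, the space $V_j$ is not a union of $r$ proper subspaces. So some
$u\in V_j$ lies in none of the $V_j(B)$. By Lemma \ref{step}, passing to
$V_j/\F u$ keeps the rank and lowers the size by one. Repeat until the size is
at most $2r-2$.

Now let $\F$ be infinite. For isomorphisms $g_j:V_j\to\F^{n_j}$, let
$\pi_{j,a}$ consist of the first $a$ coordinates of $g_j$. The conditions
\[
\dim\pi_{j,a}V_j(A)=\min(a,\dim V_j(A))\qquad\text{for all }j,\ a,\ A\subseteq Q
\]
define a nonempty open set of tuples $(g_j)$. On this set, the blocks of the
image of $Q$ in a given format, and the dimensions they span, do not depend on
$(g_j)$. So the successive indices $j$ above can be chosen independently of
$(g_j)$. At each step we may take for $u$ the last coordinate vector, because
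deleting the last coordinate is injective on each proper subspace
$\pi_{j,a}V_j(A)$ of $\F^a$. Hence one format $(a_j)$ works for all these
$(g_j)$. The corresponding tuples $(\pi_{j,a_j})$ form a nonempty open set.
\end{proof}

\begin{theo}\label{unique}
Let $\cT$ have rank $r\ge1$ and a unique minimal decomposition, and let
$|\F|\ge r$. Then $\cT$ has a restriction of size at most $3r-3$ which has rank
$r$ and a unique minimal decomposition.
\end{theo}

\begin{proof}
Repeat the first paragraph of the preceding proof with $c=3$ and part 2 of
Lemma \ref{step}.
\end{proof}

\begin{prop}\label{sharp}
For every $r\ge2$ and every field, the bounds $2r-2$ and $3r-3$ in Theorems
\ref{minor} and \ref{unique} cannot be lowered. If $\F$ is finite and
$r=|\F|+1$, then no bound independent of $d$ exists.
\end{prop}

\begin{proof}
Let $c\in\{2,3\}$. Take $c(r-1)$ factors $\F^2$, divided into $r-1$ groups of
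$c$. Let $p_0=e_1\otimes\cdots\otimes e_1$, and obtain $p_i$ from $p_0$ by
replacing $e_1$ with $e_2$ in the $i$-th group. Put $\cT=p_0+\cdots+p_{r-1}$.
In a restriction of smaller size some factor, say in the $i$-th group, has
dimension one. Then the image of $p_0$ or of $p_i$ vanishes, or these two
images have proportional factors in all but at most $c-1$ positions.

Let $c=2$. Separating the two factors of each group flattens $\cT$ to a matrix
of rank $r$, so $\rank\cT=r$. In a smaller restriction the image of $p_0+p_i$
has rank at most one, so the rank drops.

Let $c=3$. Every subfamily $A$ of the $p_i$ has $s(A)\ge3(|A|-1)$, so all
blocks are single terms. By Theorem \ref{blocks}, $\cT$ has rank $r$ and a
unique minimal decomposition. In a smaller restriction the image of $p_0+p_i$
is a matrix of rank at most two, tensored with fixed vectors. So it has rank at
most one, or it has several decompositions of length two. Hence the rank drops
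or uniqueness fails.

Finally let $r=|\F|+1$, let $v_1,\ldots,v_r$ represent the lines of $\F^2$, and
let $d\ge2r-1$. By Theorem \ref{blocks}, $\sum_iv_i^{\otimes d}$ has rank $r$.
Every linear form on $\F^2$ kills some $v_i$. So every restriction of size less
than $d$ has smaller rank.
\end{proof}

\section{Tensors of rank at most $k$}

In this section $V_j=\F^{n_j}$, $n=\max_jn_j$ and $k\ge1$. If the $j$-th factor
of a tensor is $\F^a$ with $a\ge2$, and $\lambda\in\F$, let
$\varphi_{j,\lambda}$ act on that factor by
\[
(y_1,\ldots,y_a)\longmapsto(y_2-\lambda y_1,\ \ldots,\ y_a-\lambda y_{a-1}).
\]
The kernel of this map is spanned by
$u_\lambda=(1,\lambda,\ldots,\lambda^{a-1})$. A proper subspace of $\F^a$
contains $u_\lambda$ for at most $a-1$ values of $\lambda$.

\begin{lemma}\label{descent}
Suppose that $\rank\cT>k$ and that the size of $\cT$ exceeds $3k$. Then there
is $j$ with $n_j\ge2$ such that $\rank\varphi_{j,\lambda}\cT>k$ for all but at
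most $2k(n_j-1)$ values of $\lambda$.
\end{lemma}

\begin{proof}
Let $q=\rank\cT$. Assume first that $q>2k$, and take any $j$ with $n_j\ge2$.
For $\lambda\ne\mu$ the kernels of $\varphi_{j,\lambda}$ and $\varphi_{j,\mu}$
meet trivially. So the identity of $V_j$ equals
$\alpha\varphi_{j,\lambda}+\beta\varphi_{j,\mu}$ for some linear maps
$\alpha,\beta$, and
\[
q\le\rank\varphi_{j,\lambda}\cT+\rank\varphi_{j,\mu}\cT .
\]
Hence at most one value of $\lambda$ gives rank at most $k$.

Assume now that $q\le2k$, and put $t=\lfloor(q-k-1)/2\rfloor$. Delete $t$ terms
from a minimal decomposition of $\cT$. The remaining family $Q'$ is a minimal
decomposition of a tensor $\cT'$ of rank $q-t$, and
\[
2(q-t)-2\le q+k\le3k .
\]
By Lemma \ref{free} there is $j$ such that $V_j(B)\ne V_j$ for each of the at
most $2k$ blocks $B$ of $Q'$. For all but $2k(n_j-1)$ values of $\lambda$, the
vector $u_\lambda$ lies in none of these subspaces. For such $\lambda$, Lemma
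\ref{step} gives $\rank\varphi_{j,\lambda}\cT'=q-t$. Restoring the $t$ deleted
terms, we find $\rank\varphi_{j,\lambda}\cT\ge q-2t>k$.
\end{proof}

\begin{theo}\label{test}
Let $\Lambda\subseteq\F$ have more than $2k(n-1)$ elements. The following are
equivalent.
\begin{enumerate}
\item $\rank\cT\le k$.
\item Every restriction of $\cT$ of size at most $3k$ has rank at most $k$.
\item Every tensor of size at most $3k$ obtained from $\cT$ by a possibly empty
sequence of maps $\varphi_{j,\lambda}$, $\lambda\in\Lambda$, has rank at most $k$.
\end{enumerate}
The number $3k$ cannot be replaced by any number less than $2k$.
\end{theo}

\begin{proof}
Clearly 1 implies 2, and 2 implies 3. If $\rank\cT>k$, apply Lemma
\ref{descent} with $\lambda\in\Lambda$ as long as the size exceeds $3k$. The
resulting tensor violates 3. The last assertion is Proposition \ref{sharp} with
$r=k+1$.
\end{proof}

To turn this into polynomial conditions we use two results of \cite{BPR96}.
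Consider an existential formula over $\R$ with $m$ quantified variables and
integer polynomials of degree at most $D\ge2$. It is equivalent to a quantifier
free formula whose polynomials have integer coefficients and degree $D^{O(m)}$.
If it consists of one equation and has no free variables, its truth can be
decided in time $D^{O(m)}$ times a polynomial in the bit length of the
coefficients. All implied constants, here and below, are absolute.

\begin{corol}
Let $\F$ be $\R$ or $\C$.
\begin{enumerate}
\item In every format of every order, the tensors of rank at most $k$ are
defined by a finite Boolean combination of integer polynomial equations and
inequalities of degree $(2k)^{O(k^2)}$, in the real and imaginary parts of the
entries.
\item Given the full array of rational entries of $\cT$, of total bit length
$L$, a randomized algorithm decides whether $\rank\cT\le k$ over $\F$ in time
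$(2k)^{O(k^2)}L^{O(1)}$. It never errs if $\rank\cT\le k$, and otherwise errs
with probability at most $1/4$.
\end{enumerate}
\end{corol}

\begin{proof}
A format of size at most $3k$ has at most $3k$ factors of dimension greater
than one, and their dimensions add up to at most $6k$. In such a format the
condition $\rank\le k$ is the solvability of a system of equations of degree at
most $3k$ in $O(k^2)$ real unknowns. Summing squares turns the system into one
equation of degree at most $6k$.

1. Take $\Lambda=\{0,1,\ldots,2k(n-1)\}$. Condition 3 of Theorem \ref{test}
involves finitely many linear maps with integer coefficients. Eliminate the
quantifiers in each small format, and pull the formulas back by these maps.

2. Let $N\ge1$ be the size of $\cT$. For all $j$ and $2\le a\le n_j$ choose
$\lambda_{j,a}$ independently and uniformly in $\{1,\ldots,8knN\}$. For
$\mathbf a=(a_1,\ldots,a_d)$ with $1\le a_j\le n_j$, obtain $\cT_{\mathbf a}$
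by reducing each factor to dimension $a_j$, using $\varphi_{j,\lambda_{j,a}}$
to pass from dimension $a$ to $a-1$. There are at most $L$ vectors $\mathbf a$.
Accept if every $\cT_{\mathbf a}$ of size at most $3k$ has rank at most $k$.
This takes the stated time.

Suppose that $\rank\cT>k$. Start from $\cT$, and at each step reduce the factor
given by Lemma \ref{descent}. Each step uses a new random number, independent of
the earlier ones. So it lowers the rank to $k$ or less with probability at most
$2kn/(8knN)$. There are at most $N$ steps. Hence with probability at least
$3/4$ we reach some $\cT_{\mathbf a}$ of size at most $3k$ and rank greater
than $k$.
\end{proof}

Algorithms whose running time is a function of $k$ times a fixed polynomial
were known before \cite{PSV24,BS25}, with dependence $2^{k^{O(1)}}$ in
\cite{BS25}. They work in the more demanding black box model and also find a
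decomposition. The point of part 2 is the exponent $O(k^2\log 2k)$, uniformly
in the order.

\begin{thebibliography}{MMM00}

\bibitem[AFT11]{AFT11} B. Alexeev, M. A. Forbes and J. Tsimerman, Tensor rank:
some lower and upper bounds, \emph{Proc. CCC} 2011.

\bibitem[AR08]{AR08} E. S. Allman and J. A. Rhodes, Phylogenetic ideals and
varieties for the general Markov model, \emph{Adv. Appl. Math.} 40 (2008).

\bibitem[BPR96]{BPR96} S. Basu, R. Pollack and M.-F. Roy, On the combinatorial
and algebraic complexity of quantifier elimination, \emph{J. ACM} 43 (1996).

\bibitem[BSV21]{BSV21} V. Bhargava, S. Saraf and I. Volkovich, Reconstruction
algorithms for low-rank tensors and depth-3 multilinear circuits,
\emph{Proc. STOC} 2021.

\bibitem[BS25]{BS25} V. Bhargava and D. Shringi, Faster \& deterministic FPT
algorithm for worst-case tensor decomposition, \emph{Proc. ICALP} 2025.

\bibitem[DK14]{DK14} J. Draisma and J. Kuttler, Bounded-rank tensors are
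defined in bounded degree, \emph{Duke Math. J.} 163 (2014).

\bibitem[Fri13]{Fri13} S. Friedland, On tensors of border rank $l$ in
$\C^{m\times n\times l}$, \emph{Linear Algebra Appl.} 438 (2013).

\bibitem[FG12]{FG12} S. Friedland and E. Gross, A proof of the set-theoretic
version of the salmon conjecture, \emph{J. Algebra} 356 (2012).

\bibitem[Kar22]{Kar22} T. Karam, High-rank subtensors of high-rank tensors,
preprint, 2022.

\bibitem[KS09]{KS09} Z. S. Karnin and A. Shpilka, Reconstruction of generalized
depth-3 arithmetic circuits with bounded top fan-in, \emph{Proc. CCC} 2009.

\bibitem[Kru77]{Kru77} J. B. Kruskal, Three-way arrays: rank and uniqueness of
trilinear decompositions, with application to arithmetic complexity and
statistics, \emph{Linear Algebra Appl.} 18 (1977).

\bibitem[LM04]{LM04} J. M. Landsberg and L. Manivel, On the ideals of secant
varieties of Segre varieties, \emph{Found. Comput. Math.} 4 (2004).

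\bibitem[LP23]{LP23} B. Lovitz and F. Petrov, A generalization of Kruskal's
theorem on tensor decomposition, \emph{Forum Math. Sigma} 11 (2023).

\bibitem[PSV24]{PSV24} S. Peleg, A. Shpilka and B. L. Volk, Tensor
reconstruction beyond constant rank, \emph{Proc. ITCS} 2024.

\bibitem[Sch03]{Sch03} A. Schrijver, \emph{Combinatorial Optimization:
Polyhedra and Efficiency}, Springer, 2003.

\bibitem[Shi19]{Shi19} Y. Shitov, Counterexamples to Strassen's direct sum
conjecture, \emph{Acta Math.} 222 (2019).

\end{thebibliography}

\end{document}
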